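\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{condition}[proposition]{Condition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LS}{\operatorname{LS}}

\begin{document}

\title{Fluctuation analysis for multiple scales systems passing through dense resonances, with and without noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the fluctuations of a slow-fast system around its averaged motion when the noise strength $\epsilon$ vanishes faster than the scale separation parameter $\delta$. The fast motion is a rotation of a torus of any dimension, with frequencies that depend on the slow variable, so the averaged orbit typically crosses a dense set of resonances. We prove that the fluctuations, divided by $\sqrt\delta$, converge to the solution of a linear equation driven by independent jumps, one at each resonance. The jumps are Gaussian if $\epsilon\gg\delta^{3/2}$, and otherwise come from the scattering of a pendulum. The result holds for $\epsilon\geq\delta^{2-\kappa}$, and the exponent $2$ is optimal. For almost every frequency map it also holds with no noise at all, provided that the initial point has a density. This gives the limit law of the error in the classical averaging principle for multi-frequency systems.
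\end{abstract}

\textbf{Keywords}: Fluctuations; Multiscale Diffusions; Averaging; Scattering on Resonances.

\textbf{AMS}: 60F05, 60J60, 34C29, 70K65, 70K30

\section{Introduction}

Let $(X_t,Y_t)$, $0\le t\le T$, be the process in $\R^m\times\T^n$, $\T=\R/2\pi\Z$, that starts at $(x_0,y_0)$ and solves
\begin{equation}\label{Eq:Main}
\begin{aligned}
dX_t&=\Big[\frac{\epsilon}{\delta}b(X_t,Y_t)+c(X_t,Y_t)\Big]dt+\sqrt\epsilon\,\sigma(X_t,Y_t)dW_t,\\
dY_t&=\frac1\delta\Big[\frac\epsilon\delta f(X_t)+\omega(X_t)\Big]dt+h(X_t,Y_t)dt+\frac{\sqrt\epsilon}{\delta}\big[\tau_1(X_t)dW_t+\tau_2(X_t)dB_t\big].
\end{aligned}
\end{equation}
Here $\delta\downarrow0$, $\epsilon=\epsilon(\delta)\ge0$, and $W,B$ are independent standard Wiener processes. Three regimes are customarily distinguished:
\[
\lim_{\delta\downarrow0}\frac\epsilon\delta=\begin{cases}\infty&\text{Regime 1,}\\ \gamma\in(0,\infty)&\text{Regime 2,}\\0&\text{Regime 3.}\end{cases}
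\]
Spiliopoulos \cite{S14} determined the fluctuations of the slow variable in Regimes 1 and 2, for a general ergodic fast motion. Apart from a deterministic bias, they are of order $\sqrt\epsilon$ and of Ornstein--Uhlenbeck type. This paper treats Regime 3, including its endpoint $\epsilon=0$, where \eqref{Eq:Main} is the multi-frequency system of classical perturbation theory. We find the limit of
\begin{equation}\label{Eq:eta}
\eta^\delta_t=\frac{X_t-\bar X^\delta_t}{\sqrt\delta},
\end{equation}
where $\bar X^\delta$ is obtained by averaging the slow drift over $\T^n$.

In Regime 3 the fast generator loses its ellipticity, and the Poisson equation on which \cite{S14} rests becomes singular on the resonant surfaces $k\cdot\omega(x)=0$, $k\in\Z^n\setminus\{0\}$. For $n\ge2$ the averaged orbit typically meets these at a dense set of times. We show that the whole fluctuation is created at those times. Each crossing contributes a jump, the jumps are independent in the limit, and their laws change at $\epsilon\asymp\delta^{3/2}$. Theorem \ref{T:Noise} proves this when $\epsilon\ge\delta^{2-\kappa}$, for every Diophantine averaged orbit and every initial phase. Theorem \ref{T:Det} proves it for $\epsilon=0$, for almost every frequency map $\omega$ and random initial data. Examples show that the exponent $2$ cannot be increased in the first theorem and that ``almost every'' cannot be removed from the second. The fast flow is a rotation throughout; we do not treat general fast flows in Regime 3.

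Large deviations in all three regimes are studied in \cite{FS,DS}. The central limit and moderate deviations theorems of \cite{S14,MS,RX} require a fast motion whose noise does not vanish, and Regime 3 is singled out as open for moderate deviations in \cite{HLL}. For noisy multi-frequency systems, see \cite{FW} on averaging and \cite{LSP} on escape from one resonance zone. On the deterministic side, averaging for most initial data is due to Anosov \cite{An} and Kasuga \cite{Ka}. Neishtadt \cite{N76} proved that the mean error is $O(\sqrt\delta)$ for nondegenerate frequencies; see \cite[\S6.1.9]{AKN} and \cite{N14}. A single crossing is well understood. The reduction to a pendulum goes back to Chirikov \cite{Ch}, and the scattering function, the pseudo-phase and its uniform distribution are due to Neishtadt \cite{N97}; see also \cite{GNO}. We use these notions, as well as the truncation of small divisors from \cite{N76}. The independence of successive crossings is usually justified by a heuristic phase stretching criterion \cite{NV}. The closest rigorous work is that of Dolgopyat \cite{Do}, who obtains a Markov limit under repeated crossings for systems with periodic fast motion. We know of no earlier limit law for the averaging error in the presence of dense resonances, with or without noise.

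Section \ref{S:Not} contains the assumptions and the construction of the jump laws. The theorems are stated in Section \ref{S:Main} and proved in Sections \ref{S:Noise} and \ref{S:Det}. Section \ref{S:Ex} gives examples and relates the limit to that of Regime 2.

\section{Notation, assumptions and preliminary results}\label{S:Not}

Put
\[
\nu=\epsilon/\delta,\qquad c^\delta=c+\nu b,\qquad\omega^\delta=\omega+\nu f,\qquad \alpha=\tau_1\tau_1^T+\tau_2\tau_2^T .
\]
We assume that $\nu\to0$ and that the limit
\[
\ell=\lim_{\delta\downarrow0}\epsilon/\delta^{3/2}=\lim_{\delta\downarrow0}\nu/\sqrt\delta\in[0,\infty]
\]
exists. A bar over a coefficient denotes its mean over $\T^n$, and $\hat c_j(x)$, $j\in\Z^n$, are the Fourier coefficients of $c(x,\cdot)$.

\begin{condition}\label{C:Smooth}
The coefficients of \eqref{Eq:Main} are bounded, with bounded continuous mixed derivatives up to order three in $x$ and of every order in $y$. The matrix $\alpha$ is uniformly positive definite.
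\end{condition}

Let $\bar X$ and $\bar X^\delta$ solve $\dot x=\bar c(x)$ and $\dot x=\bar c^\delta(x)$ with initial point $x_0$. Let $\Psi(t,s)$ be the propagator of $\dot z=D\bar c(\bar X_t)z$, and write $\omega_t=\omega(\bar X_t)$.

\begin{condition}\label{C:Dio}
There are $\varkappa,K>0$ such that, for all $t\in[0,T]$, all $k\in\Z^n\setminus\{0\}$ and all $j\in\Z^n$ not parallel to $k$,
\begin{enumerate}
\item $|k\cdot\omega_t|+|k\cdot\dot\omega_t|\ge\varkappa|k|^{-K}$,
\item $|k\cdot\omega_t|+|j\cdot\omega_t|\ge\varkappa(|k|+|j|)^{-K}$,
\item $k\cdot\omega_0\ne0$ and $k\cdot\omega_T\neq0$.
\end{enumerate}
\end{condition}

This condition allows capture into resonance. The next lemma shows that it holds for every $x_0$ once $\omega$ is shifted by almost any constant vector. It also holds, without a shift, for almost every $x_0$ along whose orbit $D\omega$ has rank $n$.

\begin{lemma}\label{L:Typ}
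Let $t\mapsto\omega_t$ be a random curve whose $C^2$ norm is bounded by a constant, and suppose that $\omega_t$ has a density bounded uniformly in $t$. Then Condition \ref{C:Dio} holds almost surely.
\end{lemma}

\begin{proof}
If $|k\cdot\omega_t|\le u^2$ and $|k\cdot\dot\omega_t|\le u$ for some $t$, then $|k\cdot\omega_s|\le Cu^2$ on an interval of length $u/|k|$. By Fubini's theorem this has probability at most $C|k|u$. If $|k\cdot\omega_t|+|j\cdot\omega_t|\le u$ for some $t$, the sum stays below $Cu$ on an interval of length $u/(|k|+|j|)$. Since $|k\wedge j|\geq1$, this has probability at most $C(|k|+|j|)u$. Take $u=\varkappa|k|^{-n-2}$ in the first case and $u=\varkappa(|k|+|j|)^{-2n-2}$ in the second, sum, and let $\varkappa\downarrow0$. Part (3) is immediate.
\end{proof}

With $K_1=2K+1$, Condition \ref{C:Dio}(1) implies that for $j\ne0$ and $u>0$,
\begin{equation}\label{Eq:Sub}
\big|\{t\le T:|j\cdot\omega_t|\le u\}\big|\le C|j|^{K_1}u,\qquad \#\{t\le T:j\cdot\omega_t=0\}\le C|j|^{K_1}.
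\end{equation}
Indeed, put $u_j=\varkappa|j|^{-K}$ and split $[0,T]$ into $C|j|/u_j$ intervals on which $j\cdot\dot\omega_t$ varies by at most $u_j/4$. On those that meet $\{|j\cdot\omega_t|\le u_j/2\}$ we have $|j\cdot\dot\omega_t|\ge u_j/4$. For $u>u_j/2$ the first bound is trivial.

\begin{definition}\label{D:Res}
A resonance is a pair $\rr=(k,t_*)$, with $k\in\Z^n$ primitive and $t_*=t_\rr\in[0,T]$, such that $k\cdot\omega_{t_*}=0$ and $a:=k\cdot\dot\omega_{t_*}>0$. We attach to it
\[
x_*=\bar X_{t_*},\qquad v=\nabla(k\cdot\omega)(x_*),\qquad\varsigma^2=k\cdot\alpha(x_*)k,\qquad c_k(x,\phi)=\sum_{q\ne0}\hat c_{qk}(x)e^{\ii q\phi},
\]
the function $F(\phi)=c_k(x_*,\phi)$, and the periodic function $P$ of mean zero with $P'=v\cdot F$.
\end{definition}

By Condition \ref{C:Dio}, distinct resonances occur at distinct times in $(0,T)$. For $\ell<\infty$, the motion near a resonance will be described by a pendulum with constant torque:
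\begin{equation}\label{Eq:Layer}
d\zeta_s=(a+P'(\phi_s))ds,\qquad d\phi_s=\zeta_sds+\sqrt\ell\,\varsigma\,d\tilde W_s,\qquad I_s=\int_0^sF(\phi_u)du .
\end{equation}
Note that $\zeta_s=\zeta_0+as+v\cdot I_s$. For $\ell=0$ the energy $E=\zeta^2/2-a\phi-P(\phi)$ is conserved, and we set
\[
\Xi(E)=2\int_{\phi_E}^\infty\frac{F(\phi)\,d\phi}{\sqrt{2(E+a\phi+P(\phi))}},
\]
where $\phi_E$ is the largest zero of the expression under the root.

\begin{definition}\label{D:Jump}
The jump $\xi_\rr$ is a random vector in $\R^m$ with the following law.
\begin{enumerate}
\item If $\ell=0$, then $\xi_\rr=\Xi(a\vartheta)$ with $\vartheta$ uniform on $\T$.
\item If $0<\ell<\infty$, then $\xi_\rr$ is the limit in law of $I_\infty$ as $\zeta_0\to-\infty$.
\item If $\ell=\infty$, then $\xi_\rr$ is centered Gaussian with covariance $\frac{2\pi}{a}\sum_{q\ne0}|q|^{-1}\hat F_q\hat F_q^*$.
\end{enumerate}
\end{definition}

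The following lemma justifies the definition.

\begin{lemma}\label{L:Layer}
Fix $M$ and let $S\to\infty$. The limits in $S$ below are uniform over initial points with $|\zeta_0+aS|\le M$.
\begin{enumerate}
\item Let $\ell=0$. The set $\mathcal O$ of regular values of $-a\phi-P(\phi)$ is open and of full measure, and $\Xi$ is continuous and $2\pi a$-periodic on it. If $E$ stays in a compact set $\mathcal C\subset\mathcal O/2\pi a\Z$, then $I_{2S}-\Xi(E)\to0$, and $\sup_s|I_s|$ is eventually bounded by a constant that depends only on $\mathcal C$.
\item Let $0<\ell<\infty$. Then $I_\infty$ exists almost surely, and its law has a limit as $\zeta_0\to-\infty$, uniformly in $\phi_0$. The law of $I_{2S}$ has the same limit. The variables $\sup_s|I_s|$, for $\zeta_0\le0$ and $\phi_0\in\T$, form a tight family.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1). The critical values form a closed periodic set, which is null by Sard's theorem. For large $S$ we have $E+a\phi+P(\phi)>0$ on $[\phi_0,\infty)$. Hence $\phi$ decreases to the simple zero $\phi_E$, turns, and goes to $+\infty$. Substituting $ds=d\phi/\zeta$ shows that $\Xi(E)$ is the integral of $F$ over the complete orbit. Integration by parts shows that this integral converges uniformly on $\mathcal C$, with bounded partial integrals. Finally $\zeta_0\to-\infty$ and $\zeta_{2S}=aS+O(1)\to+\infty$, so the omitted tails vanish.

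Part (2). The function $\Phi=\sum_{q\neq0}\hat F_qe^{\ii q\phi}/(\ell\varsigma^2q^2/2-\ii q\zeta)$ satisfies $|\Phi|+|\partial_\phi\Phi|\le C/|\zeta|$ and $|\partial_\zeta\Phi|\le C/\zeta^2$. It\^o's formula gives
\begin{equation}\label{Eq:LayerIto}
I_s=\Phi(\zeta_0,\phi_0)-\Phi(\zeta_s,\phi_s)+\int_0^s(a+P')\partial_\zeta\Phi\,du+\sqrt\ell\,\varsigma\int_0^s\partial_\phi\Phi\,d\tilde W .
\end{equation}
Let $|\zeta_0|\ge R$ with $R$ large, and $s_R=\inf\{s:|\zeta_0+as|<R\}\le\infty$. As long as $s\le s_R$ and $|I_s|\le R^{-1/4}$, we have $|\zeta_s|\ge|\zeta_0+as|/2$, so $\int\zeta^{-2}du\le C/R$. Doob's inequality yields
\begin{equation}\label{Eq:Far}
\Pp\Big(\sup_{s\le s_R}|I_s|\geq R^{-1/4}\Big)\le CR^{-1/2}.
\end{equation}

By Girsanov's theorem, with positive probability $\phi$ moves in unit time to a neighborhood of a zero of $P'$ and stays there for any prescribed time. So from $|\zeta_0|\le R+1$ the set $\{\zeta>R\}$ is reached with probability bounded below. By \eqref{Eq:Far} this is then true from every initial point, and hence the set is reached almost surely. By the Feller property and Dini's theorem, the hitting time is tight uniformly over compact sets of initial points. Now use \eqref{Eq:Far} before the process arrives near $\zeta=-R$ and after it reaches $\zeta=R$. This shows that $I_\infty$ exists, that $\sup_s|I_s|$ is tight, and that
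\begin{equation}\label{Eq:Settle}
I_s-I_\infty\to0\quad\text{in probability as }s-|\zeta_0|/a\to\infty,\text{ uniformly in }\zeta_0\le0\text{ and }\phi_0 .
\end{equation}

Let $U(\zeta_0,\phi_0)=\E e^{\ii\lambda\cdot I_\infty}$. Stop the process when $\zeta$ reaches $-R$. By \eqref{Eq:Far} with $R-1$ in place of $R$, for $\zeta_0\le-R$ the value $U(\zeta_0,\phi_0)$ is within $O(R^{-1/4})$ of an average of $U(-R,\cdot)$. It therefore suffices to show that the oscillation of $U(-R,\cdot)$ tends to zero.

Start the process at $(-R,\phi_0)$ and fix $g_0\in[0,2\pi]$. Put
\[
g_s=g_0(1-s/\sqrt R)^+,\qquad \phi'=\phi+g,\qquad I'_s=\int_0^sF(\phi'_u)du,\qquad\zeta'_s=-R+as+v\cdot I'_s .
\]
The difference $I'-I$ is constant after time $\sqrt R$, and $|\zeta|\ge R/2$ before that time. It\^o's formula for $\Phi(\zeta,\phi)$ and $\Phi(\zeta,\phi')$, as in \eqref{Eq:LayerIto}, gives $\E\sup_s|I'_s-I_s|^2\le CR^{-3/2}$. The pair $(\zeta',\phi')$ starts at $(-R,\phi_0+g_0)$ and solves \eqref{Eq:Layer} with the additional drift $\dot g-v\cdot(I'-I)$ in the second equation. On $[0,3R/a]$, the relative entropy of its law with respect to that of the true solution is thus at most $C(R^{-1/2}+R\cdot R^{-3/2})$. Pinsker's inequality and \eqref{Eq:Settle} give $U(-R,\phi_0+g_0)-U(-R,\phi_0)\to0$ uniformly. The statement on $I_{2S}$ follows from \eqref{Eq:Settle}.
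\end{proof}

\section{Main theorems}\label{S:Main}

Let the jumps $\xi_\rr$ be independent, and define
\begin{equation}\label{Eq:Limit}
\eta_t=\sum_{\rr:\,t_\rr\le t}\Psi(t,t_\rr)\xi_\rr,\qquad\text{that is,}\qquad \eta_t=\int_0^tD\bar c(\bar X_s)\eta_s\,ds+\sum_{\rr:\,t_\rr\le t}\xi_\rr .
\end{equation}
Since $\eta$ is discontinuous, we work in $L^2=L^2([0,T];\R^m)$.

\begin{theorem}\label{T:Noise}
Assume Conditions \ref{C:Smooth} and \ref{C:Dio}. Let $\epsilon/\delta\to0$ and $\epsilon\ge\delta^{2-\kappa}$ for some $\kappa>0$. Then $\sum_\rr|\xi_\rr|<\infty$ almost surely. For every $y_0$, the variables $\sup_{t\le T}|\eta^\delta_t|$ are tight as $\delta\downarrow0$, and for all nonresonant times $s_1,\dots,s_d$,
\[
(\eta^\delta,\eta^\delta_{s_1},\dots,\eta^\delta_{s_d})\Longrightarrow(\eta,\eta_{s_1},\dots,\eta_{s_d})\quad\text{in }L^2\times\R^{md}.
\]
If $b$ and $c$ are trigonometric polynomials in $y$, the lower bound on $\epsilon$ can be replaced by $\epsilon/\delta^2\to\infty$.
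\end{theorem}

\begin{remark}
We have $(\bar X^\delta_t-\bar X_t)/\nu\to\int_0^t\Psi(t,s)\bar b(\bar X_s)ds$. Centering at $\bar X$ therefore adds the drift $\ell\,\bar b(\bar X_t)$ to \eqref{Eq:Limit} if $\ell<\infty$, while for $\ell=\infty$ this deterministic term dominates. The threshold $\epsilon\asymp\delta^{3/2}$ mirrors the threshold $\delta\asymp\epsilon^{3/2}$ found in \cite{S14} for Regime 1.
\end{remark}

For the deterministic system we give ``almost every'' a meaning in the spirit of prevalence \cite{HSY}. Fix an integer $r\ge4$, a number $\lambda_0>0$, and a smooth compactly supported $\psi\ge0$ that is positive on $[0,1]^m$. With $U_0$ and $U_{\mu,z}$ independent and uniform on $[-1,1]^n$, set
\begin{equation}\label{Eq:Field}
\varpi(x)=\lambda_0\Big(U_0+\sum_{\mu\ge1}2^{-r\mu}\sum_{z\in\Z^m}U_{\mu,z}\,\psi(2^\mu x-z)\Big).
\end{equation}
Then $\|\varpi\|_{C^{r-1}}\le C\lambda_0$, so the perturbation can be as smooth (to any finite order) and as small as we wish. It does not depend on $\delta$ and does not change $\bar X$.

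\begin{theorem}\label{T:Det}
Assume Condition \ref{C:Smooth} and $m\ge2$. Let $(x_0,y_0)$ have a law $\rho$ whose first marginal is absolutely continuous, and suppose that $t\mapsto\bar X_t$ is injective on $[0,T]$ for $\rho$-almost every $x_0$. For almost every $\varpi$, the system with frequency map $\omega+\varpi$ satisfies Condition \ref{C:Dio} for $\rho$-almost every $x_0$, and the following hold.
\begin{enumerate}
\item If $\epsilon=0$, then as $\delta\downarrow0$,
\[
(x_0,\eta^\delta,\eta^\delta_T)\Longrightarrow(x_0,\eta,\eta_T)\quad\text{in }\R^m\times L^2\times\R^m ,
\]
where, given $x_0$, the process $\eta$ is \eqref{Eq:Limit} with $\ell=0$.
\item The same is true along a sequence $(\epsilon_i,\delta_i)$, fixed in advance, such that $\epsilon_i=o(\delta_i^{3/2})$ and $\sum_i\delta_i^{d}<\infty$ for some $d>0$.
\end{enumerate}
\end{theorem}

In part (1), $\varpi$ is frozen and \eqref{Eq:Main} is an autonomous ordinary differential equation. The only randomness is in the initial point. Part (2) covers the noise levels between $0$ and $\delta^{2-\kappa}$.

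\section{Proof of Theorem \ref{T:Noise}}\label{S:Noise}

Let $\beta=\sqrt\delta$ if $\ell<\infty$ and $\beta=\nu$ if $\ell=\infty$. This is the width of a resonance zone. The only properties of $\omega^\delta$ that we use are
\begin{equation}\label{Eq:Family}
\|\omega^\delta-\omega\|_\infty\le C\beta,\qquad\|\omega^\delta-\omega\|_{C^1}\to0,\qquad\|\omega^\delta\|_{C^3}\le C .
\end{equation}
The lower bound on $\epsilon$ enters only in Lemma \ref{L:Unif}. Both facts will be needed in Section \ref{S:Det}.

For $L\ge1$ put
\[
\varrho=\inf\{t:|\eta^\delta_t|\ge L\},\qquad p_L=\limsup_{\delta\downarrow0}\Pp(\varrho\le T).
\]
Constants $C$ do not depend on $\delta$, $L$, $j$, or the parameter $S$ introduced below. We write $o_P(1)$ for a term that tends to zero in probability, uniformly in time, as $\delta\downarrow0$ with $L$ and $S$ fixed. For $t\le T\wedge\varrho$,
\begin{equation}\label{Eq:Close}
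|j\cdot\omega^\delta(X_t)-j\cdot\omega_t|\le CL|j|\beta .
\end{equation}
Together with \eqref{Eq:Sub}, this gives
\begin{equation}\label{Eq:Occ}
\big|\{t\le T\wedge\varrho:|j\cdot\omega^\delta(X_t)|\le u\}\big|\le C|j|^{K_1+1}(u+L\beta).
\end{equation}

\begin{lemma}\label{L:Osc}
Let $G\in C^2_b(\R^m)$, $j\ne0$, $K_2=K_1+5$ and $0\le s<s'\le T$. Put
\[
\mathcal I=\sup_{s\le t\le s'\wedge\varrho}\Big|\int_s^tG(X_u)e^{\ii j\cdot Y_u}du\Big| .
\]
\begin{enumerate}
\item We have $\E\mathcal I\le CL|j|^{K_2}\|G\|_{C^2}\sqrt\delta$.
\item If $\beta\le w\le1$ and $|j\cdot\omega^\delta(X_u)|\ge w$ for $s\le u\le s'\wedge\varrho$, the bound improves by the factor $\sqrt{\beta/w}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize $\|G\|_{C^2}=1$, and take $w=\beta$ in part (1). Let $d(x)=w+|j\cdot\omega^\delta(x)|$. By \eqref{Eq:Occ},
\[
\int_0^{T\wedge\varrho}d(X_u)^{-2}du\le M/w,\qquad M=CL|j|^{K_1+1}.
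\]
Let $\chi_0$ be smooth, zero on $[-1/2,1/2]$ and one outside $[-1,1]$. Put $\chi=\chi_0(j\cdot\omega^\delta/w)$, except that we take $\chi=1$ in part (1) when $\ell=\infty$. Define
\[
\Phi(x,y)=\frac{G(x)\chi(x)e^{\ii j\cdot y}}{\frac\nu2\,j\cdot\alpha(x)j-\ii j\cdot\omega^\delta(x)} .
\]
On the support of $\chi$ the denominator is at least $d/C$ in modulus, and $d\le C|j|$. Hence $|\nabla_x^l\Phi|\le C|j|^{2l}d^{-1-l}$ for $l=0,1,2$.

The generator of \eqref{Eq:Main} is $\delta^{-1}(\omega^\delta\cdot\nabla_y+\frac\nu2\alpha:\nabla^2_y)+\mathcal A$, where
\[
\mathcal A=c^\delta\cdot\nabla_x+h\cdot\nabla_y+\tfrac{\nu\delta}2\sigma\sigma^T:\nabla_x^2+\nu\,\sigma\tau_1^T:\nabla_x\nabla_y .
\]
Since $d\ge\sqrt\delta$, we have $|\mathcal A\Phi|\le C|j|^4d^{-2}$. It\^o's formula gives
\begin{equation}\label{Eq:Ito}
\begin{aligned}
\int_s^tG\chi\,e^{\ii j\cdot Y}du={}&-\delta\,\Phi(X,Y)\Big|_s^t+\delta\int_s^t\mathcal A\Phi\,du\\
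&+\sqrt{\nu\delta}\int_s^t\big[\nabla_y\Phi\cdot(\tau_1dW+\tau_2dB)+\delta\,\nabla_x\Phi\cdot\sigma dW\big].
\end{aligned}
\end{equation}
The first two terms on the right are bounded by $C|j|^4M\delta/w$. The martingale has quadratic variation at most $C|j|^4M\nu\delta/w$. As $\nu,\sqrt\delta\le C\beta$, this proves (2), and also (1) for $\ell=\infty$. For $\ell<\infty$ the remaining integral of $|1-\chi|$ is at most $4w^2\int d^{-2}du\le4M\sqrt\delta$.
\end{proof}

The factor $L$ in this lemma is essential for what follows. Because it enters linearly, the high harmonics can be absorbed in the proof of tightness, and only finitely many resonances need a detailed analysis.

\subsection{The phase at a resonance}\label{SS:Phase}

Fix a resonance $(k,t_*)$ and a large $S$. Let
\[
Z=k\cdot\omega^\delta,\qquad\phi_t=k\cdot Y_t,\qquad t_1=t_*-S\beta,\qquad\mathcal E=\{\varrho>t_1\}.
\]
In this subsection $\ell=0$. The pendulum energy on entering the resonance zone is
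\[
E^\delta=\frac{Z(X_{t_1})^2}{2\delta}-a\phi_{t_1}-P(\phi_{t_1}).
\]
We first express it through a quantity that the deterministic part of the dynamics nearly conserves.

Let $\varphi_s$ be the flow of $\bar c^\delta$. In a fixed neighborhood of $x_*$ we have $\bar c^\delta\cdot\nabla Z\ge a/2$. There, let $s(x)$ be the signed time at which $\varphi_sx$ meets $\{Z=0\}$, and put
\begin{equation}\label{Eq:A}
A(x)=\int_0^{s(x)}Z(\varphi_sx)\,ds,\qquad\text{so that}\quad\bar c^\delta\cdot\nabla A=-Z .
\end{equation}
We have $\nabla A=\int_0^{s(x)}D\varphi_s^T\nabla Z(\varphi_sx)ds$ and $Z(x)=-\int_0^{s(x)}(\bar c^\delta\cdot\nabla Z)(\varphi_sx)ds$. Dividing both by $s(x)$ shows that $\mathsf n=\nabla A/Z$ is bounded in $C^2$. It also shows that $\mathsf n\to-v/a$ and $A/Z^2\to-1/(2a)$ as $x\to x_*$ and $\delta\downarrow0$.

\begin{lemma}\label{L:Pseudo}
Let $\ell=0$ and $t_0=t_*-\Delta$, where $\sqrt\delta\ll\Delta\le\delta^{\kappa}$ for some $\kappa>0$ and $\nu\Delta/\delta$ is bounded. There is a point $\hat X=X_{t_0}+O(\delta)$, determined by $X_{t_0}$, $Y_{t_0}$ and $\omega^\delta(X_{t_0})$, and a continuous martingale $\mathcal M$ with $\mathcal M_{t_0}=0$, such that on $\mathcal E$
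\begin{align*}
-E^\delta/a&=\phi_{t_0}+P(\phi_{t_0})/a+A(\hat X)/\delta+\mathcal M_{t_1}+o_P(1),\\
\langle\mathcal M\rangle_{t_1}&=\varsigma_*^2\,\nu\Delta/\delta+o_P(1),\qquad \varsigma_*^2=\frac{\varsigma^2}{2\pi}\int_0^{2\pi}(1+P'/a)^2d\phi>0 .
\end{align*}
If $b,c$ are trigonometric polynomials in $y$, then $\Delta\to0$ may replace $\Delta\le\delta^\kappa$.
\end{lemma}

\begin{proof}
For $t_0\le t\le t_1\wedge\varrho$, the point $X_t$ stays in a ball of radius $C\Delta$ about $x_*$. By Condition \ref{C:Dio}(2), on this ball $|j\cdot\omega^\delta|\ge C^{-1}|j|^{-K}$ for all $j\notin\Z k$ with $|j|\le\delta^{-\kappa/(2K+2)}$. Summing over these $j$, define
\[
\Phi(x,y)=\sum_j\frac{\hat c^\delta_j(x)e^{\ii j\cdot y}}{\ii j\cdot\omega^\delta(x)} .
\]
This function is bounded in $C^2$ on the ball. By smoothness in $y$, the omitted nonresonant harmonics of $c^\delta$ sum to $O(\delta)$. For trigonometric polynomials the sum is finite, and $\Delta\to0$ suffices. Put $\hat X_t=X_t-\delta\Phi(X_t,Y_t)$ and $\hat X=\hat X_{t_0}$. It\^o's formula gives
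\begin{align*}
d\hat X_t&=\big[\bar c^\delta(\hat X_t)+c_k^\delta(\hat X_t,\phi_t)+O(\delta+\nu)\big]dt+O(\sqrt{\nu\delta})\,d(W,B),\\
d\phi_t&=\big[Z(\hat X_t)/\delta+O(1)\big]dt+\sqrt{\nu/\delta}\;k\cdot(\tau_1dW+\tau_2dB).
\end{align*}

Let $H(x,\cdot)$ be the primitive of $-\mathsf n(x)\cdot c_k^\delta(x,\cdot)$ with mean zero. On the ball, $H(x,\cdot)\to P/a$ in $C^2(\T)$ and $|\nabla A|\le C\Delta$. Consider the pseudo-phase
\[
\theta_t=\phi_t+A(\hat X_t)/\delta+H(\hat X_t,\phi_t).
\]
In its It\^o differential, the coefficient of $\delta^{-1}dt$ is
\[
Z+\nabla A\cdot(\bar c^\delta+c_k^\delta)+Z\partial_\phi H=0 .
\]
What remains is
\begin{align*}
d\theta_t&=\Big[O\Big(1+\frac{\nu\Delta}{\delta}\Big)+\frac{\nu}{2\delta}\Big(\frac{\varsigma^2}aP''(\phi_t)+o(1)\Big)\Big]dt+d\mathcal M_t,\\
d\langle\mathcal M\rangle_t&=\frac\nu\delta\Big[\varsigma^2\Big(1+\frac{P'(\phi_t)}a\Big)^2+o(1)\Big]dt .
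\end{align*}
By Lemma \ref{L:Osc}(1), a smooth function of $\phi_t$ with mean zero has time integral $O(\sqrt\delta)$ in probability. Since $\nu/\sqrt\delta\to0$, the drift integrates to $o_P(1)$, and $\langle\mathcal M\rangle_{t_1}$ is as stated. Finally, $Z(X_{t_1})/\sqrt\delta$ is bounded on $\mathcal E$, so $\theta_{t_1}=-E^\delta/a+o(1)$.
\end{proof}

\begin{lemma}\label{L:Unif}
Let $\ell=0$ and $t'<t_*$. Under the assumptions of Theorem \ref{T:Noise}, on an extension of the probability space there is a variable $\vartheta^\delta$, uniform on $\T$ and independent of the path of $(X,Y)$ stopped at $t'\wedge\varrho$, such that
\[
E^\delta/a=\vartheta^\delta+o_P(1)\pmod{2\pi}\quad\text{on }\mathcal E .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:Pseudo} with $\Delta=R\delta/\nu$, where $R$ is fixed. By the Dambis--Dubins--Schwarz theorem, $\mathcal M=\tilde W(\langle\mathcal M\rangle)$ for a Wiener process $\tilde W$ independent of $\mathcal F_{t_0}$. On $\mathcal E$, therefore, $-E^\delta/a$ equals an $\mathcal F_{t_0}$-measurable variable plus $\tilde W(R\varsigma_*^2)+o_P(1)$. Modulo $2\pi$, the conditional law of this sum given $\mathcal F_{t_0}$ tends to the uniform law in total variation as $R\to\infty$. Use a maximal coupling, and let $R\to\infty$ slowly as $\delta\downarrow0$.
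\end{proof}

\subsection{Crossing a resonance}

Let $\mathcal W_\rr=[t_*-S\beta,t_*+S\beta]$ and
\[
J^\rr_t=\frac1{\sqrt\delta}\int_{\mathcal W_\rr\cap[0,t]}c^\delta_k(X_s,k\cdot Y_s)\,ds .
\]
We abbreviate $\limsup_{S\to\infty}\limsup_{\delta\downarrow0}$ by $\LS$.

\begin{proposition}\label{P:Cross}
Let $\rr$ be a resonance.
\begin{enumerate}
\item There is a function $\pi_\rr$, independent of $L$, with $\pi_\rr(u)\to0$ as $u\to\infty$ and
\[
\LS\ \Pp\Big(\sup_{t\le T\wedge\varrho}|J^\rr_t|>u\Big)\le\pi_\rr(u).
\]
\item Let $t'<t_\rr$, and let $V$ be a function of the path on $[0,t']$ with $|V|\le1$, possibly depending on $\delta$ and $S$. For $\lambda\in\R^m$,
\[
\LS\ \big|\E\big[V\big(e^{\ii\lambda\cdot J^\rr_T}-\E e^{\ii\lambda\cdot\xi_\rr}\big)\big]\big|\le C(\lambda)\,p_L .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In (2) we may replace $V$ by $V\one_{\{\varrho>t'\}}$ and disregard what happens after $\varrho$, at a cost $O(p_L)$.

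\emph{The case $\ell<\infty$.} Write $t=t_1+s\sqrt\delta$ with $0\le s\le2S$, and put $\zeta^\delta_s=Z(X_t)/\sqrt\delta$ and $\phi^\delta_s=k\cdot Y_t$. On $\mathcal E$, \eqref{Eq:Close} gives $|\zeta_0^\delta+aS|\le CL$ for small $\delta$. For $j\notin\Z k$, the divisor $|j\cdot\omega^\delta(X_t)|$ is bounded below by a positive constant on $\mathcal W_\rr$, up to time $\varrho$. By Lemma \ref{L:Osc}(2), with part (1) as a summable bound, the nonresonant harmonics contribute $o_P(1)$ to $\zeta^\delta$. Hence, up to time $\varrho$,
\begin{gather*}
\zeta^\delta_s=\zeta_0^\delta+\int_0^s(a+P'(\phi^\delta_u))du+o_P(1),\qquad \phi^\delta_s=\phi_0^\delta+\int_0^s\zeta^\delta_udu+\sqrt\ell\,\varsigma\tilde W_s+o_P(1),\\
J^\rr_t=\int_0^sF(\phi^\delta_u)du+o(1).
\end{gather*}
Here $\tilde W$ is the rescaled increment of $k\cdot(\tau_1(x_*)W+\tau_2(x_*)B)/\varsigma$ after $t_1$, a Wiener process independent of $\mathcal F_{t_1}$. By Gronwall's lemma, $J^\rr_t=I_s+o_P(1)$ up to time $\varrho$, where $I$ is given by \eqref{Eq:Layer} with initial point $(\zeta_0^\delta,\phi_0^\delta)$.

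If $\ell>0$, both claims follow from Lemma \ref{L:Layer}(2), applied conditionally on $\mathcal F_{t_1}$. If $\ell=0$, choose a compact set $\mathcal C\subset\mathcal O/2\pi a\Z$ whose interior has almost full measure. By Lemma \ref{L:Unif}, the event that $\mathcal E$ occurs and $E^\delta\notin\mathcal C$ has small probability, whatever $L$ is. Lemma \ref{L:Layer}(1) then gives (1). It also shows that $J^\rr_T-\Xi(a\vartheta^\delta)\to0$ in probability on $\{\varrho>T\}$, in the iterated limit. This gives (2).

\emph{The case $\ell=\infty$.} Write $t=t_*+\nu s$ with $|s|\le S$. Up to time $\varrho$ we have $Z(X_t)/\nu=as+z+o(1)$, where $z=Z(\bar X^\delta_{t_*})/\nu$ is bounded. Sum \eqref{Eq:Ito} over $j=qk$, with $\chi=1$. All terms other than the $\nabla_y\Phi$ martingale are of order $\delta/\nu=o(\sqrt\delta)$. So $J^\rr=\mathcal M+o_P(1)$ up to time $\varrho$, where $\mathcal M$ is a martingale stopped at $\varrho$ and
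\[
d\langle\mathcal M\rangle=\big[\varsigma^2\,\Pi\Pi^T(as+z,\phi_t)+o(1)\big]ds,\qquad\Pi(u,\phi)=\sum_{q\ne0}\frac{\ii\hat F_qe^{\ii q\phi}}{q\varsigma^2/2-\ii u}.
\]
Since $|\Pi|\le C/(1+|u|)$, we get $|\langle\mathcal M\rangle|\le C+o(1)$, and Doob's inequality gives (1). By Lemma \ref{L:Osc}(1), the primitive in $s$ of $e^{\ii q\phi_t}$ is $o_P(1)$ for $q\neq0$. After an integration by parts, we may therefore replace $\Pi\Pi^T$ by its mean over $\phi$. Thus on $\{\varrho>T\}$, in the iterated limit,
\[
\langle\mathcal M\rangle_T\to\sum_{q\ne0}\hat F_q\hat F_q^*\int_\R\frac{\varsigma^2\,ds}{q^2\varsigma^4/4+a^2s^2}=\frac{2\pi}a\sum_{q\ne0}\frac{\hat F_q\hat F_q^*}{|q|}.
\]
Part (2) follows, because $\exp(\ii\lambda\cdot\mathcal M+\frac12\langle\lambda\cdot\mathcal M\rangle)$ is a bounded martingale.
\end{proof}

\subsection{Tightness}

Let $\Gamma_t=\delta^{-1/2}\int_0^t(c^\delta-\bar c^\delta)(X_s,Y_s)ds$. The slow noise contributes $\sqrt\nu\int\sigma dW$ to $\eta^\delta$, so Taylor's formula gives, for $t\le T\wedge\varrho$,
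\begin{equation}\label{Eq:Lin}
\eta^\delta_t=\int_0^tD\bar c(\bar X_s)\eta^\delta_s\,ds+\Gamma_t+o_P(1).
\end{equation}
Let $\mathfrak R_N$ be the finite set of resonances with $|k|\le N$, and write
\[
\Gamma_t=\sum_{\rr\in\mathfrak R_N}J^\rr_t+\mathcal R_t .
\]
The remainder $\mathcal R$ has two parts. The first consists of the harmonics whose primitive direction $k$ has $|k|>N$; it is bounded by Lemma \ref{L:Osc}(1). The second consists of the harmonics in each direction with $|k|\le N$, integrated outside the windows of that direction. There, by transversality and \eqref{Eq:Close}, $|k\cdot\omega^\delta(X_t)|\ge S\beta/C_k$ up to time $\varrho$, once $S$ is large and $\delta$ small. By Lemma \ref{L:Osc}(2), this part is $O(S^{-1/2})$ for fixed $N$ and $L$. Therefore
\begin{equation}\label{Eq:Rem}
\LS\ \E\sup_{t\le T\wedge\varrho}|\mathcal R_t|\le L\Sigma_N,\qquad\Sigma_N=C\sum_{|j|>N}|j|^{K_1+K_2}\big(\|\hat b_j\|_{C^2}+\|\hat c_j\|_{C^2}\big),
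\end{equation}
and $\Sigma_N\to0$ as $N\to\infty$.

On $\{\varrho\le T\}$, Gronwall's lemma gives $L\le C_0\sup_{t\le\varrho}|\Gamma_t|+o_P(1)$, with $C_0=e^{T\|D\bar c\|_\infty}$. By Proposition \ref{P:Cross}(1), \eqref{Eq:Rem} and Markov's inequality,
\[
p_L\le\sum_{\rr\in\mathfrak R_N}\pi_\rr\Big(\frac{L}{3C_0|\mathfrak R_N|}\Big)+3C_0\Sigma_N .
\]
Let $L\to\infty$ and then $N\to\infty$. We obtain $p_L\to0$, which is the tightness of $\sup_t|\eta_t^\delta|$.

\subsection{Identification of the limit}

Since $p_L\to0$, the left side in Proposition \ref{P:Cross}(2) is zero. Apply this to the resonances of $\mathfrak R_N$ in the order of their times. It shows that $(J^\rr_T)_{\rr\in\mathfrak R_N}$ converges in law to the independent family $(\xi_\rr)_{\rr\in\mathfrak R_N}$, as $\delta\downarrow0$ and then $S\to\infty$.

By \eqref{Eq:Sub}, there are at most $C|k|^{K_1}$ resonances in the direction $k$. Bound each $\E[|J_T^\rr|;\varrho>T]$ by Lemma \ref{L:Osc}(1) and pass to the limit. For $N'>N$ this gives
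\[
\Pp\Big(\sum_{\rr\in\mathfrak R_{N'}\setminus\mathfrak R_N}|\xi_\rr|>u\Big)\le p_L+L\Sigma_N/u .
\]
Hence $\sum_\rr|\xi_\rr|<\infty$ almost surely.

The process $J^\rr_t$ differs from $J^\rr_T\one_{\{t\ge t_\rr\}}$ only on $\mathcal W_\rr$, whose length tends to zero, and its supremum is tight. Also, $\LS\,\Pp(\sup_t|\mathcal R_t|>u)\le p_L+L\Sigma_N/u$, which is small if we choose first $L$ and then $N$ large. So $\Gamma$ converges in law to $\sum_{t_\rr\le t}\xi_\rr$ in $L^2$, jointly with its values at $s_1,\dots,s_d$. By \eqref{Eq:Lin},
\[
\eta^\delta_t=\Gamma_t+\int_0^t\Psi(t,s)D\bar c(\bar X_s)\Gamma_s\,ds+o_P(1),
\]
and the continuous mapping theorem completes the proof of Theorem \ref{T:Noise}. \qed

\section{Proof of Theorem \ref{T:Det}}\label{S:Det}

Because of the term $U_0$ in \eqref{Eq:Field}, Lemma \ref{L:Typ} applies for every $x_0$. By Fubini's theorem, almost every $\varpi$ is \emph{good}, in the sense that Condition \ref{C:Dio} holds for $\omega+\varpi$ and $\rho$-almost every $x_0$. The law $\rho$ is a countable mixture of laws whose first marginal has a bounded, compactly supported density, so we assume that it is of this kind.

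Put $\kappa=1/(2r+4)$. We may assume $\nu\le\delta^{1-\kappa}$, since Theorem \ref{T:Noise} covers the other terms of the sequence in part (2). Choose the level $\mu=\mu(\delta)$ so that
\[
\Delta:=2^{-\mu}\in\big(\tfrac12\delta^{2\kappa},\delta^{2\kappa}\big].
\]
Then
\begin{equation}\label{Eq:Scales}
\Delta^r\ll\sqrt\delta\ll\Delta,\qquad\Delta^{r+1}/\delta\to\infty,\qquad\nu\Delta/\delta\to0 .
\end{equation}
Thus the level $\mu$ of $\varpi$ is too small to move the resonances, but large enough to turn the phases many times. We first average over this level, then remove the average by concentration, and finally pass from a sequence of values of $\delta$ to all of them.

\subsection{Averaging over one level}

\begin{lemma}\label{L:Resample}
Fix $\varpi$ and $x_0$ such that Condition \ref{C:Dio} holds and $\bar X$ is injective. Replace the coefficients $U_{\mu,z}$ at the level $\mu=\mu(\delta)$ by fresh independent copies. Then, with respect to these copies and the noise, the conclusions of Theorem \ref{T:Noise} hold. The limit is the one with $\ell=0$ for the original map $\omega+\varpi$.
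\end{lemma}

\begin{proof}
By \eqref{Eq:Scales} and $r\ge4$, the resampled frequency map $\omega^\delta$ satisfies \eqref{Eq:Family} relative to $\omega+\varpi$, uniformly in the new coefficients. So we need only reprove Lemma \ref{L:Unif}.

Since $a>0$, we have $\bar c(x_*)\ne0$. For a large constant $R$, put $t_0=t_*-2R\Delta$, and choose $z\in\Z^m$ with $\bar X_{t_*-R\Delta}/\Delta-z\in[0,1)^m$. Let $U$ be the new coefficient of the bump $\psi(x/\Delta-z)$. The support of the bump lies within $C\Delta$ of $\bar X_{t_*-R\Delta}$. So for large $R$ and small $\delta$ it has two properties:
\begin{itemize}
\item its distance from $\{\bar X_t:t\le t_0\}$ is at least $\Delta$, by injectivity;
\item $Z<0$ on it, for all values of the coefficients.
\end{itemize}
By the first property, the path stopped at $t_0\wedge\varrho$ does not depend on $U$, and neither does $\hat X$. By the second, the surface $\{Z=0\}$ and the time $s(x)$ do not depend on $U$.

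Apply Lemma \ref{L:Pseudo} with $2R\Delta$ in place of $\Delta$. The martingale is $o_P(1)$ by \eqref{Eq:Scales}. By \eqref{Eq:A}, on $\mathcal E$,
\[
-E^\delta/a=\theta'+(k\cdot U)\,\frac{\lambda_0\Delta^r}{\delta}\int_0^{s(\hat X)}\psi(\varphi_s\hat X/\Delta-z)\,ds+o_P(1),
\]
where $\theta'$ does not depend on $U$. The curve $\varphi_s\hat X$ stays within $O(L\sqrt\delta)$ of $\bar X_{t_0+s}$, so the integral is at least $\Delta/C$. The coefficient of $k\cdot U$ therefore tends to infinity. Since $k\cdot U$ has a fixed density, the sum of the first two terms is asymptotically uniform modulo $2\pi$ in total variation, conditionally on everything except $U$. A maximal coupling gives $\vartheta^\delta$.
\end{proof}

\subsection{Concentration}

Let $\mathfrak f$ be a bounded Lipschitz function on $\R^m\times L^2\times\R^m$. With $\E$ the expectation over the noise, if there is any, set
\[
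\Theta_\delta(\varpi)=\int\E\Big[\mathfrak f(x_0,\eta^\delta,\eta^\delta_T)\,\one_{\{\sup_t|\eta_t^\delta|<\log(1/\delta)\}}\Big]d\rho .
\]
Let $\bar\Theta_\delta$ be the average of $\Theta_\delta$ over the coefficients at level $\mu(\delta)$. By Lemma \ref{L:Resample} and dominated convergence, for every good $\varpi$,
\begin{equation}\label{Eq:Mean}
\bar\Theta_\delta(\varpi)\to\int\E\,\mathfrak f(x_0,\eta,\eta_T)\,d\rho\qquad\text{as }\delta\downarrow0 .
\end{equation}

Partition $\R^m$ into cubes $Q$ of side $\Delta$, and let $\Theta_Q$ be the contribution of $x_0\in Q$ to $\Theta_\delta$. At most $C\Delta^{-m}$ of these are nonzero, and $|\Theta_Q|\le C\Delta^m$. Because of the indicator, $\Theta_Q$ involves only those bumps of level $\mu$ that lie within $C\Delta$ of the averaged arc issued from the center of $Q$. If two cubes share a bump, then the center of one lies within $C\Delta$ of the averaged orbit of the other center, taken over $[-T,T]$. Hence each cube shares bumps with at most $C/\Delta$ others.

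The cubes can therefore be split into $C/\Delta$ classes, within each of which the $\Theta_Q$ are independent given the other levels. As in \cite{Ja}, H\"older's inequality over the classes and Hoeffding's lemma bound the expectation of $e^{\lambda(\Theta_\delta-\bar\Theta_\delta)}$ by $\exp(C\lambda^2\Delta^{-1}\Delta^{-m}\Delta^{2m})$. Since $m\ge2$,
\begin{equation}\label{Eq:Conc}
\Pp\big(|\Theta_\delta-\bar\Theta_\delta|>u\big)\le2\exp(-u^2\Delta^{1-m}/C)\le2\exp(-u^2\delta^{-2\kappa}/C).
\end{equation}
Let $(\delta_i)$ be a sequence along which the right side is summable for every $u>0$. By the Borel--Cantelli lemma, \eqref{Eq:Mean} holds along it with $\Theta_\delta$ in place of $\bar\Theta_\delta$, for almost every $\varpi$. The choice $\mathfrak f=1$ shows that the indicator can be removed, and a countable convergence determining family of functions $\mathfrak f$ gives weak convergence. This proves part (2).

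\subsection{From a sequence to all values of $\delta$}

Now let $\epsilon=0$. Gronwall's lemma bounds the sensitivity of the solution to $\delta$ only by $e^{C/\sqrt\delta}$, which is too large to combine with \eqref{Eq:Conc}. The next lemma shows that the true sensitivity is much smaller.

\begin{lemma}\label{L:Sens}
Assume Conditions \ref{C:Smooth} and \ref{C:Dio}, and let $\epsilon=0$ and $\kappa>0$. For all small $\delta$, if $\sup_t|\eta^\delta_t|<\log(1/\delta)$ and $|\delta'-\delta|\le\exp(-\delta^{-\kappa})$, then $\sup_t|\eta^{\delta'}_t-\eta^\delta_t|\le\delta$.
\end{lemma}

\begin{proof}
Write a solution of the linearized equation along $(X,Y)$ as $(\delta u,w)$. Then
\[
\dot u=\delta^{-1}D_yc\,w+D_xc\,u,\qquad\dot w=(D\omega+\delta D_xh)u+D_yh\,w .
\]
Let $N=\delta^{-\kappa'}$, where $0<\kappa'<\kappa/(4(n+K_1+2))$, and let $d_j=\sqrt\delta+|j\cdot\omega(X_t)|$. Along the solution define
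\[
\mathcal Q=\sum_{0<|j|\le N}\chi_0\Big(\frac{j\cdot\omega}{\sqrt\delta}\Big)\frac{D_y(\hat c_je^{\ii j\cdot y})}{\ii j\cdot\omega},\qquad\Lambda=N\sum_{0<|j|\le N}d_j^{-1}\ge C^{-1}.
\]
Then $|\mathcal Q|\le C\Lambda$ and $|\dot\Lambda|\le C\Lambda^2$. Moreover $\dot{\mathcal Q}=\delta^{-1}D_yc+O(\Lambda^2)$, because $\delta^{-1}\le4d_j^{-2}$ wherever the $j$-th cutoff differs from one, and the harmonics with $|j|>N$ sum to $O(\delta)$. With $u'=u-\mathcal Qw$, we obtain
\[
|\dot u'|\le C(\Lambda|u'|+\Lambda^2|w|),\qquad|\dot w|\le C(|u'|+\Lambda|w|).
\]
So $|w|+|u'|/\Lambda$ grows at a rate at most $C\Lambda$. By \eqref{Eq:Occ} with $L=\log(1/\delta)$,
\[
\int_0^T\Lambda\,dt\le CN^{n+K_1+2}\log(1/\delta).
\]
Changing back to the original variables costs a power of $\delta$. Hence, for small $\delta$, the linearized propagator between any two times is bounded by $\exp(\delta^{-\kappa/2})$.

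By Duhamel's formula, the difference $e_t$ of the solutions for $\delta'$ and $\delta$ satisfies
\[
|e_t|\le C\exp(\delta^{-\kappa/2})\int_0^t\big(\delta^{-1}|e_s|^2+\delta^{-2}|\delta'-\delta|\big)ds .
\]
A continuity argument gives $|e_t|\le\exp(-\delta^{-\kappa}/2)$ on $[0,T]$, and the claim follows.
\end{proof}

Take $\delta_1$ small and $\delta_{i+1}=\delta_i-\exp(-\delta_i^{-\kappa})$, with $\kappa=1/(2r+4)$ as before. This sequence decreases to zero and has at most $1+\exp((2/\delta)^{\kappa})$ terms in $[\delta/2,\delta]$. So the bound \eqref{Eq:Conc} is summable along it. For almost every $\varpi$, the convergence in part (1) therefore holds along $(\delta_i)$, and $\rho\{\sup_t|\eta^{\delta_i}_t|<\log(1/\delta_i)\}\to1$. By Lemma \ref{L:Sens},
\[
\sup_{\delta_{i+1}\le\delta\le\delta_i}\ \sup_{t\le T}|\eta^\delta_t-\eta^{\delta_i}_t|\to0\quad\text{in $\rho$-probability.}
\]
This proves part (1). \qed

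\section{Examples and connections to Regime 2}\label{S:Ex}

Consider the system
\begin{equation}\label{Eq:Ex}
dX^1_t=dt,\qquad dX^2_t=\cos Y_t\,dt,\qquad dY_t=\frac1\delta\,\omega(X^1_t)\,dt+\frac{\sqrt\epsilon}\delta\,dB_t,
\end{equation}
with $\omega$ made bounded outside a large interval. Only the second component of $\eta^\delta$ is nonzero, and we identify $\eta^\delta$ with it.

\subsection{One resonance}

Let $\omega(x^1)=x^1$, $X^1_0=-1$ and $T=2$. There is one resonance, at $t=1$, with $a=1$, $P=0$ and $\Xi(E)=\sqrt{2\pi}\cos(\pi/4-E)$. By Theorem \ref{T:Noise}, $\eta^\delta_T$ converges to the arcsine variable $\sqrt{2\pi}\cos\vartheta$ if $\delta^2\ll\epsilon\ll\delta^{3/2}$. It converges to a centered Gaussian variable of variance $\pi$ if $\delta^{3/2}\ll\epsilon\ll\delta$.

For $\epsilon=\gamma\delta$, the covariance formula of \cite{S14}, written for a periodic fast variable, gives the variance
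\[
\int_0^t\frac{\gamma/2}{\gamma^2/4+(s-1)^2}\,ds
\]
for $\eta_t$. As $\gamma\downarrow0$ the integrand tends to a point mass $\pi$ at $s=1$. The Gaussian jump is thus what remains of the diffusion of Regime 2, whereas the arcsine law cannot be seen from that regime.

If $\epsilon=O(\delta^2)$, the energy $E^\delta$ is explicit, and the arguments of Section \ref{S:Noise} give
\[
\eta^\delta_T=\sqrt{2\pi}\cos\Big(y_0-\frac1{2\delta}+\frac\pi4+\frac{\sqrt\epsilon}\delta B_1\Big)+o_P(1).
\]
The mean of the leading term oscillates as $\delta\downarrow0$, so there is no limit law. The exponent $2$ in Theorem \ref{T:Noise} is therefore optimal.

\subsection{An exceptional deterministic system}

Let $\epsilon=0$, $\omega(x^1)=(x^1)^2-1$ and $T=5$. Let $x_0$ be uniform on $[-3,-2]\times[0,1]$, and let $y_0$ be independent and uniform on $\T$. Condition \ref{C:Dio} holds and the averaged orbits are injective. However, the phases at the two resonances differ by $4/(3\delta)$ for every initial point. The method of stationary phase gives
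\[
\eta^\delta_T=2\sqrt\pi\,\cos\Big(\frac2{3\delta}-\frac\pi4\Big)\cos\vartheta^\delta+o(1),
\]
with $\vartheta^\delta$ uniform on $\T$, and this has no limit law. Theorem \ref{T:Det} is thus false for some frequency maps. It shows that almost every perturbation \eqref{Eq:Field}, however small, destroys this interference and makes the jumps independent in the limit.

\begin{thebibliography}{99}

\bibitem{An} D.V. Anosov, Averaging in systems of ordinary differential equations with rapidly oscillating solutions, \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, Vol. 24 (1960), pp. 721--742.

\bibitem{AKN} V.I. Arnold, V.V. Kozlov, A.I. Neishtadt, \emph{Mathematical Aspects of Classical and Celestial Mechanics}, 3rd ed., Springer, 2006.

\bibitem{Ch} B.V. Chirikov, The passage of a nonlinear oscillatory system through resonance, \emph{Soviet Phys. Dokl.}, Vol. 4 (1959), pp. 390--394.

\bibitem{Do} D. Dolgopyat, \emph{Repulsion from resonances}, M\'em. Soc. Math. France, No. 128, 2012.

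\bibitem{DS} P. Dupuis, K. Spiliopoulos, Large deviations for multiscale diffusions via weak convergence methods, \emph{Stochastic Process. Appl.}, Vol. 122 (2012), pp. 1947--1987.

\bibitem{FS} M.I. Freidlin, R. Sowers, A comparison of homogenization and large deviations, with applications to wavefront propagation, \emph{Stochastic Process. Appl.}, Vol. 82 (1999), pp. 23--52.

\bibitem{FW} M.I. Freidlin, A.D. Wentzell, Averaging principle for stochastic perturbations of multifrequency systems, \emph{Stoch. Dyn.}, Vol. 3 (2003), pp. 393--408.

\bibitem{GNO} Y. Gao, A. Neishtadt, A. Okunev, On phase at a resonance in slow-fast Hamiltonian systems, arXiv:2212.13293.

\bibitem{HLL} W. Hong, G. Li, S. Li, Multi-scale McKean--Vlasov SDEs: moderate deviation principle in different regimes, arXiv:2306.11569.

\bibitem{HSY} B.R. Hunt, T. Sauer, J.A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.}, Vol. 27 (1992), pp. 217--238.

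\bibitem{Ja} S. Janson, Large deviations for sums of partly dependent random variables, \emph{Random Structures Algorithms}, Vol. 24 (2004), pp. 234--248.

\bibitem{Ka} T. Kasuga, On the adiabatic theorem for the Hamiltonian system of differential equations in the classical mechanics I--III, \emph{Proc. Japan Acad.}, Vol. 37 (1961), pp. 366--382.

\bibitem{LSP} N. Lingala, N. Sri Namachchivaya, I. Pavlyukevich, Random perturbations of a periodically driven nonlinear oscillator: escape from a resonance zone, arXiv:1510.08919.

\bibitem{MS} M.R. Morse, K. Spiliopoulos, Moderate deviations principle for systems of slow-fast diffusions, arXiv:1611.05903.

\bibitem{N76} A.I. Neishtadt, Averaging in multifrequency systems II, \emph{Soviet Phys. Dokl.}, Vol. 21 (1976), pp. 80--82.

\bibitem{N97} A.I. Neishtadt, Scattering by resonances, \emph{Celestial Mech. Dynam. Astronom.}, Vol. 65 (1997), pp. 1--20.

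\bibitem{N14} A.I. Neishtadt, Averaging, passage through resonances, and capture into resonance in two-frequency systems, \emph{Russian Math. Surveys}, Vol. 69 (2014), pp. 771--843.

\bibitem{NV} A.I. Neishtadt, A.A. Vasiliev, Destruction of adiabatic invariance at resonances in slow-fast Hamiltonian systems, arXiv:nlin/0511050.

\bibitem{RX} M. R\"ockner, L. Xie, Averaging principle and normal deviations for multiscale stochastic systems, \emph{Comm. Math. Phys.}, Vol. 383 (2021), pp. 1889--1937.

\bibitem{S14} K. Spiliopoulos, Fluctuation analysis and short time asymptotics for multiple scales diffusion processes, \emph{Stoch. Dyn.}, Vol. 14 (2014), 1350026; arXiv:1306.1499.

\end{thebibliography}
\end{document}
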